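\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\;{\rm d}}
\newcommand{\ic}{\mathbf{i}}
\newcommand{\boA}{\mathcal{A}}
\newcommand{\boB}{\mathcal{B}}
\newcommand{\boC}{\mathcal{C}}
\newcommand{\boG}{\mathcal{G}}
\newcommand{\boJ}{\mathcal{J}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boS}{\mathcal{S}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Weak convergence for products of random matrices]{Characterization of
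the limit laws for arbitrary products of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the logarithm of the norm of a product of invertible matrices
which are either i.i.d.\ or given by a locally constant cocycle over a
Gibbs-Markov map. Under a second moment condition, and without any
irreducibility, proximality or positivity assumption, we prove that it
always converges in distribution at the scale $\sqrt n$, as does the
whole vector of logarithms of singular values. The possible limits for
the norm are exactly the finite maxima of Brownian last passage times.
For strongly irreducible unimodular products with infinite second
moment, we prove that the limit theorems are those of i.i.d.\ sums,
with the same necessary and sufficient conditions.
\end{abstract}
\maketitle

\section{Introduction and results}

Let $g_1,g_2,\dots$ be a stationary sequence in $\GL_d(\R)$, and let
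$L_n=g_1\cdots g_n$. This paper deals with the convergence in
distribution of $(\log\norm{L_n}-A_n)/B_n$, when the matrices are
independent or are read along the orbits of a Gibbs-Markov map. For
$d=1$, $\log\norm{L_n}$ is a Birkhoff sum. Completing the work of
Aaronson and Denker \cite{AD}, Gou\"ezel \cite{G10} showed that such a
sum has no exotic limit theorem: coboundaries aside, the limits are
normal or stable, and their domains of attraction are the classical
ones.

For $d\geq 2$, the problem goes back to Bellman \cite{Bel} and to
Furstenberg and Kesten \cite{FK}. The law of large numbers only needs
integrability, but the known central limit theorems need positivity or
an algebraic assumption on the group generated by the matrices. Our
main result removes these assumptions. Under a second moment condition,
a limit law always exists. It can be exotic (the largest eigenvalue of
a GUE matrix is an example), and we determine all the laws that occur.
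Our second result is that the characterization of \cite{G10} for
infinite variance remains true for strongly irreducible unimodular
products.

The main difficulty is cancellation. If the matrices are put in block
triangular form, then $L_n$ is a sum over paths that move from one
diagonal block to another. The largest term gives an upper bound for
the norm. However, the terms have signs, and whole families of them may
cancel identically. We identify the paths that survive in terms of the
algebra spanned by the group. An inequality in the tensor powers of
this algebra (Lemma~\ref{lem:tensor}) then shows that each of them
contributes to the norm.

\subsection{The setting, and known results}
\label{subsec:setting}

We use Euclidean operator norms, and we write
\[
  N(g)=1+\log\max\left(\norm{g},\norm{g^{-1}}\right).
\]
We consider two models. In both of them, products in the reverse order
are covered by transposition.

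In the \emph{independent model}, the $g_k$ are i.i.d., with an
arbitrary distribution. We let $\Gamma_0$ be the semigroup generated by
its support.

In the \emph{Gibbs-Markov model}, $T$ is a mixing Gibbs-Markov map in
the sense of \cite{G10}. Thus $T$ preserves a probability measure $m$
on a bounded metric space $X$, which has a countable partition $\alpha$
into sets of positive measure, and the following holds modulo $0$.
\begin{itemize}
\item Each $a\in\alpha$ is mapped bijectively onto a union of elements
of $\alpha$, and distances in $a$ are multiplied by at least
$\gamma^{-1}>1$.
\item The logarithms of the jacobians of the inverse branches
$T(a)\to a$ are uniformly Lipschitz.
\item There is a finite subset of $\alpha$ whose images cover $X$, and
such that each $T(a)$ contains one of its elements.
\item For $a,b\in\alpha$, we have $b\subset T^n(a)$ for all large $n$.
\end{itemize}
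We take $F:X\to\GL_d(\R)$ constant on each element of $\alpha$, and set
$g_k=F\circ T^{k-1}$. Fix $a_*\in\alpha$. A \emph{loop} is a sequence
$a_0,\dots,a_n$ in $\alpha$ with $n\geq1$, $a_0=a_n=a_*$ and
$a_{k+1}\subset T(a_k)$. We let $\Gamma_0$ be the semigroup of the
products $F(a_0)\cdots F(a_{n-1})$ along loops.

In both models, the Zariski closure of $\Gamma_0$ in $\GL_d(\R)$ is a
group. We denote by $G$ its identity component for the Zariski
topology. The model is \emph{strongly irreducible} if $\Gamma_0$
preserves no finite union of proper nonzero subspaces, or equivalently
if $G$ acts irreducibly on $\R^d$.

In the independent model, the central limit theorem was proved for
positive matrices in \cite{FK}. For strongly irreducible models with
exponential moments, it is due to Le Page \cite{LP}, Guivarc'h and
Raugi \cite{GR}, and Goldsheid and Guivarc'h \cite{GG}. Benoist and
Quint \cite{BQ} obtained it under the optimal condition
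$N(g_1)\in L^2$, and much recent work concerns the speed of convergence
\cite{CDMP,CSXZ}. This theory extends to reductive groups, where maxima
of finitely many gaussian variables appear (see \cite{BQ,BQbook}).
Under irreducibility assumptions, it also extends to dependent matrices
\cite{Bou,PP}. For groups that are not reductive, the growth rates are
described in \cite{FKi,Hen}, and fluctuations have been studied in
special cases such as the affine group of the line \cite{Gri}. We know
of no general result on the existence of a limit law.

\subsection{Limit theorems for products of matrices}

By a Brownian motion in $\R^I$, we mean a centered one with an
arbitrary, possibly degenerate, covariance.

\begin{definition}
\label{def:lpp}
Let $I$ be a finite set, let $\beta=(\beta_i)_{i\in I}$ be a Brownian
motion, and let $\boC$ be a nonempty finite set of sequences
$(i_0,\dots,i_r)$ in $I$, of arbitrary lengths. The associated
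\emph{last passage process} is
\[
  W(t)=\max_{(i_0,\dots,i_r)\in\boC}\ \
  \max_{0=t_0\leq t_1\leq\dots\leq t_{r+1}=t}\ \
  \sum_{j=0}^r\bigl(\beta_{i_j}(t_{j+1})-\beta_{i_j}(t_j)\bigr).
\]
\end{definition}

Convergence of processes will mean convergence in distribution in the
Skorokhod space. All our limits are continuous.

\begin{thm}
\label{thm:main}
In either model, assume that $N(g_1)\in L^2$, and let $\lambda$ be the
top Lyapunov exponent. Then
\[
  \left(\frac{\log\norm{L_{\lfloor nt\rfloor}}-nt\lambda}{\sqrt n}
  \right)_{t\geq0}
\]
converges to a last passage process. Conversely, every last passage
process is the limit for some independent model.
\end{thm}

Let us describe the limit. Let $\boA$ be the linear span of $G$ in the
space of matrices. It is a unital algebra. By the principal theorem of
Wedderburn \cite{Pie},
\begin{equation}
\label{eq:wedderburn}
  \boA=\Bigl(\bigoplus_{i\in I}\boS_i\Bigr)\oplus\boJ,
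\end{equation}
where the radical $\boJ$ is an ideal with $\boJ^d=0$, and the first
summand is a unital subalgebra which is the direct product of simple
algebras $\boS_i$. Let $e_i$ be the unit of $\boS_i$. The projection
$\rho_i:\boA\to\boS_i$ is an algebra morphism. Letting $\boS_i$ act on
its simple module, we view $\rho_i$ as an irreducible representation of
$G$. We say that $(i_0,\dots,i_r)$ is a \emph{chain} if
\begin{equation}
\label{eq:chain}
  e_{i_0}\,\boA\, e_{i_1}\,\boA\cdots\boA\, e_{i_r}\neq\{0\}.
\end{equation}
A single index is a chain, and a chain remains a chain if an entry is
deleted or repeated. Since $e_i\boA e_j\subset\boJ$ for $i\ne j$, a
chain whose consecutive entries are distinct has at most $d$ entries.

Each $\rho_i$ has a growth rate $\lambda_i$, and the fluctuations of
the $\log\norm{\rho_i}$ around these rates converge jointly to a
Brownian motion $\beta$. In the independent model with
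$\Gamma_0\subset G$, these are the growth rate and the fluctuations of
$\log\norm{\rho_i(L_n)}$. The general definition is in
Paragraph~\ref{subsec:L2}. We have $\lambda=\max\lambda_i$, and we call
$i$ \emph{dominant} if $\lambda_i=\lambda$. \emph{The limit in
Theorem~\ref{thm:main} is the last passage process associated to
$\beta$ and to the set $\boC$ of chains of dominant indices with
distinct consecutive entries.}

\begin{rmk}
The variable $W(1)$ is gaussian or constant if and only if all the
$\beta_i$ with $i$ dominant coincide (see Appendix~\ref{sec:app}). This
is the case for strongly irreducible models, where $I$ has one element.
If $G$ is reductive, then $\boJ=0$ and $W(1)$ is the maximum of the
$\beta_i(1)$ over dominant $i$. At the other extreme, suppose that
$\boA$ is the algebra of all upper triangular matrices, that all
indices are dominant, and that $\beta$ is standard. Then $W(1)$ is the
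variable introduced by Glynn and Whitt \cite{GW}. It is distributed as
the largest eigenvalue of a $d\times d$ GUE matrix \cite{Bar,GTW}.
\end{rmk}

The proof applies to all exterior powers at the same time. Denote by
$s_1(g)\geq\dots\geq s_d(g)$ the singular values of $g$, and by
$\chi_1\geq\dots\geq\chi_d$ the Lyapunov exponents.

\begin{cor}
\label{cor:singular}
In either model, if $N(g_1)\in L^2$, the vector
$\bigl((\log s_j(L_n)-n\chi_j)/\sqrt n\bigr)_{1\leq j\leq d}$ converges
in distribution.
\end{cor}

We now turn to infinite variance. No regularity of the tails is assumed
in the next statement.

\begin{thm}
\label{thm:heavy}
Assume that the model is strongly irreducible, that $|\det g_1|=1$, and
that $\log\norm{g_1}\notin L^2$. Let $Z_1,Z_2,\dots$ be i.i.d.\ copies
of $\log\norm{g_1}$. For any sequence $B_n>0$ and any nonconstant
random variable $W$, the following are equivalent.
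\begin{enumerate}
\item There are $A_n\in\R$ such that $(\log\norm{L_n}-A_n)/B_n$
converges in distribution to $W$.
\item There are $A'_n\in\R$ such that $(Z_1+\dots+Z_n-A'_n)/B_n$
converges in distribution to $W$.
\end{enumerate}
\end{thm}

Under these assumptions, $\log\norm{L_n}$ therefore has a nondegenerate
limit law if and only if $\log\norm{g_1}$ is in the domain of
attraction of a normal or stable law, and no other limit is possible.
In particular, the moment condition in Theorem~\ref{thm:main} cannot be
weakened.

Convergence to stable laws was proved by Hennion and Herv\'e \cite{HH}
for positive matrices, and by P\'eneau \cite{Pen26} for independent
models that are strongly irreducible and proximal. The main new point
of Theorem~\ref{thm:heavy} is the implication $(1)\Rightarrow(2)$. For
random walks on hyperbolic spaces and the normalization $\sqrt n$, a
converse of this kind is due to Choi \cite{Choi}.

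\begin{rmk}
Theorem~\ref{thm:heavy} needs an algebraic assumption. If
$g_k=\left(\begin{smallmatrix}1&e^{\xi_k}\\0&1\end{smallmatrix}\right)$
with $\xi_k\geq0$, then
$\log\norm{L_n}=\max_{k\leq n}\xi_k+O(\log n)$, and Fr\'echet laws
occur as limits. We do not classify the limits of reducible products
with infinite variance. Note also that our cocycles are locally
constant, whereas \cite{G10} allows much less regular observables when
$d=1$.
\end{rmk}

\subsection{A more general setting}

We will only use one property of the two models: the sequence $(g_k)$
can be cut into i.i.d.\ blocks along which irreducible representations
have almost multiplicative norms.

A \emph{word} $w$ is a finite, possibly empty, sequence of invertible
matrices, called its letters. We write $|w|$ for its length, $[w]$ for
the product of its letters, and $N(w)$ for the sum of $N$ over its
letters. Let $N^{(1)}(w)\geq N^{(2)}(w)$ be the two largest values of
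$N$ on the letters, counted with multiplicity, a missing value being
$0$. Given a stationary sequence $(g_k)$, let $p(y)=P(N(g_1)>y)$. A
random word $w$ is \emph{tame} if there are $c,C>0$ such that
$E(e^{c|w|})\leq C$ and
\begin{equation}
\label{eq:tame}
  E\bigl(e^{c|w|}\,1_{N^{(j)}(w)>y}\bigr)\leq C\,p(y)^j
  \qquad\text{for }j=1,2\text{ and all }y\geq0.
\end{equation}

\begin{definition}
\label{def:dec}
A \emph{block decomposition} of $(g_k)$ is a representation of this
sequence, on an extension of the probability space, as a concatenation
of words $w_0w_1w_2\cdots$ where $w_1,w_2,\dots$ are i.i.d.\ and tame.
We then write $h_k=[w_k]$ and $h_{a,b}=h_{a+1}\cdots h_b$. The
\emph{group} of the decomposition is the Zariski closure of the
semigroup generated by the support of the law of $h_1$.

Let $G$ be a Zariski connected algebraic subgroup of $\GL_d(\R)$. The
sequence $(g_k)$ is \emph{$G$-decomposable} if, for any finite family
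of irreducible rational representations $\rho$ of $G$, it has a block
decomposition with group $G$ such that $P(|w_1|=0)>0$ and, for some
constant $C$, almost surely,
\begin{equation}
\label{eq:mult}
  \bigl|\log\norm{\rho(h_{a,c})}-\log\norm{\rho(h_{a,b})}
  -\log\norm{\rho(h_{b,c})}\bigr|\leq C
\end{equation}
for all $0\leq a\leq b\leq c$ and all $\rho$ in the family.
\end{definition}

If $\pi$ is a rational representation of $\GL_d(\R)$, the definitions
\eqref{eq:wedderburn} and \eqref{eq:chain} apply to the span of
$\pi(G)$. They give a growth rate $\lambda_\pi$ and a set $\boC_\pi$ of
chains of dominant indices.

\begin{thm}
\label{thm:general}
Let $(g_k)$ be a $G$-decomposable stationary sequence.
\begin{enumerate}
\item Assume $N(g_1)\in L^2$. For $\pi$ in any finite family of
rational representations of $\GL_d(\R)$, the processes
$(\log\norm{\pi(L_{\lfloor nt\rfloor})}-nt\lambda_\pi)/\sqrt n$
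converge jointly to the last passage processes associated to the sets
$\boC_\pi$ and to a common Brownian motion.
\item If $G$ is irreducible on $\R^d$, $|\det g_1|=1$ and
$\log\norm{g_1}\notin L^2$, then the conclusion of
Theorem~\ref{thm:heavy} holds.
\end{enumerate}
\end{thm}

\begin{prop}
\label{prop:dec}
Both models of Paragraph~\ref{subsec:setting} are $G$-decomposable,
without any moment assumption.
\end{prop}

These two statements give the convergence in Theorem~\ref{thm:main},
and Theorem~\ref{thm:heavy}. They also give
Corollary~\ref{cor:singular}, since
$s_1(g)\cdots s_j(g)=\norm{\wedge^jg}$.

We prove Theorem~\ref{thm:general} in Section~\ref{sec:using}, and
Proposition~\ref{prop:dec} in Section~\ref{sec:dec}. The latter proof
is a short variant of the method of pivotal times, introduced by
Gou\"ezel \cite{G22} and adapted to matrices by P\'eneau \cite{Pen24}.
Appendix~\ref{sec:app} contains the converse part of
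Theorem~\ref{thm:main} and the criterion for gaussian limits.

\section{Using block decompositions}
\label{sec:using}

Given a block decomposition, let $\tau_k=|w_1|+\dots+|w_k|$ and
$\bar\tau=E|w_1|\in(0,\infty)$. We write $o_P(b_n)$ for random
variables whose quotient by $b_n$ tends to $0$ in probability.

\subsection{Almost additive functions}

The following lemma is of a familiar type, see \cite{BH,MS}.

\begin{lem}
\label{lem:additive}
Let $q$ be a measurable function from words to a Euclidean space, and
let $Q(a,b)=q(w_{a+1}\cdots w_b)$. Assume that
$|Q(a,c)-Q(a,b)-Q(b,c)|\leq C_0$ almost surely, for all
$0\leq a\leq b\leq c$.
\begin{enumerate}
\item The variance of $Q(0,n)-\sum_{l=1}^nQ(l-1,l)$ is $O(n)$.
\item If $Q(0,1)\in L^2$, there is a vector $\Lambda$ such that
$(Q(0,\lfloor nt\rfloor)-nt\Lambda)/\sqrt n$ converges to a Brownian
motion.
\end{enumerate}
\end{lem}
\begin{proof}
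Fix $K\geq1$, and let $R_j=Q(0,jK)-\sum_{l=1}^jQ((l-1)K,lK)$. Then
$|R_j-R_{j-1}|\leq C_0$. For $j\leq J$, the difference $R_J-R_j$ is
within $C_0$ of a variable independent of $w_1,\dots,w_{jK}$. Hence the
martingale $E(R_J\mid w_1,\dots,w_{jK})-E(R_J)$ is within $2C_0$ of
$R_j-E(R_j)$, and its increments are bounded by $6C_0$. Doob's
inequality gives
\begin{equation}
\label{eq:doob}
  E\Bigl(\max_{j\leq J}|R_j-E(R_j)|^2\Bigr)\leq CJ,
\end{equation}
with $C$ independent of $K$. For $K=1$, this proves (1).

Assume $Q(0,1)\in L^2$. The sequence $E(Q(0,n))$ is additive up to
$C_0$, so it equals $n\Lambda+O(1)$ for some $\Lambda$. Moreover,
$\max_{l\leq n}|Q(l-1,l)|=o_P(\sqrt n)$, so that for fixed $K$ we may
round times to multiples of $K$. By Donsker's theorem, the centered and
rescaled partial sums of the i.i.d.\ vectors $Q((l-1)K,lK)$ converge to
a Brownian motion $\beta^{(K)}$. By \eqref{eq:doob}, the upper limit in
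$n$ of the Prokhorov distance between the process in (2) and
$\beta^{(K)}$ tends to $0$ as $K\to\infty$. The laws of the
$\beta^{(K)}$ thus form a Cauchy sequence. Its limit is the law of a
Brownian motion, and (2) follows.
\end{proof}

\subsection{Absence of cancellations}

In this paragraph, $G$ is Zariski connected, $\pi$ is a rational
representation of $G$, and $\boA$ is the span of $\pi(G)$, decomposed
as in \eqref{eq:wedderburn}. We will often use that a finite
intersection of nonempty Zariski open subsets of $G$ is nonempty, and
therefore meets every Zariski dense subset.

The first lemma says that cancellations along a chain can be undone by
inserting bounded elements of $\boA$. When $\boA$ is simple, it reduces
to the quasi-multiplicativity of irreducible families of matrices
\cite{Feng}. In general, the difficulty is that the component of $x_j$
in $\boJ$ may be much larger than $\rho_{i_j}(x_j)$.

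\begin{lem}
\label{lem:tensor}
Let $(i_0,\dots,i_r)$ be a chain. There is $c>0$ such that, for all
$x_0,\dots,x_r\in\boA$,
\[
  \sup_{a_j\in\boA,\ \norm{a_j}\leq1}\norm{x_0a_1x_1\cdots a_rx_r}
  \geq c\prod_{j=0}^r\norm{\rho_{i_j}(x_j)}.
\]
\end{lem}
\begin{proof}
Consider the algebra $\boB=\boA^{\otimes(r+1)}$. For
$a=(a_1,\dots,a_r)$, let $\Theta_a:\boB\to\boA$ be the linear map
sending $x_0\otimes\dots\otimes x_r$ to $x_0a_1x_1\cdots a_rx_r$. Then
$\norm{x}_*=\sup_{\norm{a_j}\leq1}\norm{\Theta_a(x)}$ is a seminorm on
$\boB$, with kernel $K=\bigcap_a\ker\Theta_a$. This kernel is a
two-sided ideal. Indeed, if $u=u_0\otimes\dots\otimes u_r$ and
$v=v_0\otimes\dots\otimes v_r$, then
$\Theta_a(uxv)=u_0\Theta_{a'}(x)v_r$ with $a'_j=v_{j-1}a_ju_j$. By
\eqref{eq:chain}, the idempotent $e=e_{i_0}\otimes\dots\otimes e_{i_r}$
is not in $K$.

Let $R=\rho_{i_0}\otimes\dots\otimes\rho_{i_r}$. It is an algebra
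morphism from $\boB$ onto $\boS=\boS_{i_0}\otimes\dots\otimes\boS_{i_r}$.
We claim that the ideal $R(K)$ is proper. Otherwise, there is $x\in K$
with $R(x)=R(e)$, and $exe-e$ is in the kernel of the restriction of
$R$ to $e\boB e$. We have $e\boB e=\bigotimes_je_{i_j}\boA e_{i_j}$ and
$e_i\boA e_i=\boS_i\oplus e_i\boJ e_i$. This kernel is therefore a
finite sum of nilpotent ideals of $e\boB e$, and it is nilpotent. It
follows that $exe$ is invertible in the algebra $e\boB e$, whose unit
is $e$. As $exe\in K$, we get $e\in K$, a contradiction.

Fix a norm $|\cdot|$ on $\boS/R(K)$. The map $\boB\to\boS/R(K)$ induced
by $R$ vanishes on $K$. Since the dimension is finite,
$|R(x)|\leq C\norm{x}_*$ for all $x\in\boB$.

Let now $y_j\in\boS_{i_j}$ be nonzero. As $\boS_{i_j}$ is simple, $y_j$
generates it as a two-sided ideal. Hence $y_0\otimes\dots\otimes y_r$
generates $\boS$, and it cannot belong to $R(K)$. By compactness of the
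unit spheres, $|y_0\otimes\dots\otimes y_r|\geq c'\prod\norm{y_j}$ for
some $c'>0$. Taking $y_j=\rho_{i_j}(x_j)$ concludes the proof.
\end{proof}

The second lemma says that a bounded number of random steps performs
the insertion almost as well as the best choice.

\begin{lem}
\label{lem:escape}
Consider a block decomposition with group $G$ and $P(|w_1|=0)>0$.
\begin{enumerate}
\item As $\ell\to\infty$, $P(\varphi(\pi(h_{0,\ell}))=0)$ tends to $0$,
uniformly over the nonzero linear forms $\varphi$ on $\boA$.
\item For any $\epsilon>0$, there are $\ell$ and $c>0$ with the
following property. If $U_1,\dots,U_r$ are independent copies of
$\pi(h_{0,\ell})$, and $\Theta$ is a multilinear map from $\boA^r$ to a
finite dimensional normed space, then
\[
  P\bigl(\norm{\Theta(U_1,\dots,U_r)}\geq c^r\norm{\Theta}\bigr)
  \geq1-r\epsilon.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mu$ be the law of $h_1$, let $D=\dim\boA$, and let $M\geq D$.
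Choose successively $\gamma_1,\dots,\gamma_M$ in the semigroup
generated by the support of $\mu$, so that $\pi(\gamma_j)$ is outside
all the subspaces spanned by fewer than $D$ of its predecessors. Any
$D$ of the $\pi(\gamma_j)$ are then linearly independent. This persists
when each $\gamma_j$ moves in a small neighborhood $O_j\subset G$.
Hence a hyperplane of $\boA$ meets fewer than $D$ of the sets
$\pi(O_j)$.

Since $\mu$ has an atom at the identity, there is $\ell_0$ with
$\mu^{*\ell_0}(O_j)>0$ for all $j$. Let $\nu$ be the average of the
measures $\mu^{*\ell_0}(\,\cdot\mid O_j)$, and write
$\mu^{*\ell_0}=\theta\nu+(1-\theta)\nu'$ with $0<\theta<1$. Split
$h_{0,\ell}$ into groups of $\ell_0$ factors. Except with probability
$(1-\theta)^{\lfloor\ell/\ell_0\rfloor}$, one of the groups is drawn
from $\nu$. Condition on the position of the first such group and on
all the other factors. Then
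$\varphi(\pi(h_{0,\ell}))=\varphi(u\pi(\gamma)v)$, where $u,v\in\pi(G)$
are fixed and $\gamma$ has law $\nu$. The form $x\mapsto\varphi(uxv)$
is nonzero, so this vanishes with probability at most $D/M$. As $M$ is
arbitrary, (1) follows.

Choose $\ell$ such that the probability in (1) is less than $\epsilon$
for all $\varphi\neq0$. There is $c>0$ such that
$P(|\varphi(U_1)|<c)\leq\epsilon$ whenever $\norm{\varphi}=1$. Indeed,
a limit $\varphi$ of counterexamples with $c\to0$ would satisfy
$P(\varphi(U_1)=0)\geq\epsilon$, by Fatou's lemma. A linear map can be
composed with a linear form of norm one without changing its norm, so
(2) holds for $r=1$. For general $r$, apply this to the linear map
$x\mapsto\Theta(x,\cdot,\dots,\cdot)$, condition on $U_1$, and use
induction.
\end{proof}

\subsection{The square integrable case}
\label{subsec:L2}

We prove the first part of Theorem~\ref{thm:general}. Choose a block
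decomposition as in Definition~\ref{def:dec}, for the family of all the
$\rho_i$ attached to the given representations $\pi$. We write
$\rho_i(h)$ instead of $\rho_i(\pi(h))$.

Since $N(w_1)\leq|w_1|N^{(1)}(w_1)$, the bound \eqref{eq:tame} gives
$N(w_1)\in L^2$. Hence
\begin{equation}
\label{eq:maxN}
  \max_{l\leq n}N(w_l)=o_P(\sqrt n).
\end{equation}
For a rational representation $\rho$, we have
$\log\norm{\rho(h_l)^{\pm1}}\leq CN(w_l)$. Apply
Lemma~\ref{lem:additive} to the vector formed by the
$\log\norm{\rho_i(h_{a,b})}$ and by $\tau_b-\tau_a$. Let $\Lambda_i$ be
the drift of the coordinate $i$, and set
\[
  \lambda_i=\Lambda_i/\bar\tau,\qquad
  S_i(k)=\log\norm{\rho_i(h_{0,k})}-\lambda_i\tau_k.
\]
Then $(S_i(\lfloor nt\rfloor)/\sqrt n)_i$ converges to a Brownian
motion $\tilde\beta$. The Brownian motion of the theorem will be
$\beta(t)=\tilde\beta(t/\bar\tau)$. Let $\Omega_n(\delta)$ be the
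maximum of $|S_i(b)-S_i(a)|$ over all $i$ and all $a,b\leq n$ with
$|b-a|\leq\delta n+1$. By tightness, for any $\epsilon>0$,
\begin{equation}
\label{eq:modulus}
  \lim_{\delta\to0}\limsup_{n\to\infty}
  P(\Omega_n(\delta)>\epsilon\sqrt n)=0.
\end{equation}

Fix one of the representations $\pi$. Let $D$ be its dimension, and let
$\lambda=\lambda_\pi$ be the maximum of the corresponding $\lambda_i$.
For $a\leq b$, define
\begin{align*}
  Y(a,b)&=\log\norm{\pi(h_{a,b})}-\lambda(\tau_b-\tau_a),\\
  \Psi(a,b)&=\max_{(i_0,\dots,i_r)\in\boC_\pi}\ \
  \max_{a=k_0\leq\dots\leq k_{r+1}=b}\ \
  \sum_{j=0}^r\bigl(S_{i_j}(k_{j+1})-S_{i_j}(k_j)\bigr).
\end{align*}

\begin{lem}
\label{lem:upper}
We have
$\max_{0\leq a\leq b\leq n}(Y(a,b)-\Psi(a,b))^+=o_P(\sqrt n)$.
\end{lem}
\begin{proof}
Write $\pi(h_l)=\sum_i\rho_i(h_l)+z_l$ with $z_l\in\boJ$. Then
$\norm{z_l}\leq C\norm{\pi(h_l)}$. Expand the product $\pi(h_{a,b})$.
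Since $\boJ^D=0$, we obtain at most $Cn^D$ terms of the form
\[
  \rho_{i_0}(h_{a,k_1-1})\,z_{k_1}\,\rho_{i_1}(h_{k_1,k_2-1})\,z_{k_2}
  \cdots z_{k_r}\,\rho_{i_r}(h_{k_r,b}),
\]
with $r<D$ and $a<k_1<\dots<k_r\leq b$. Such a term vanishes unless
$(i_0,\dots,i_r)$ is a chain. Let
$S'_i(k)=S_i(k)-(\lambda-\lambda_i)\tau_k$, $k_0=a$ and $k_{r+1}=b$. By
\eqref{eq:mult} and \eqref{eq:maxN}, uniformly in $a\leq b\leq n$,
\begin{equation}
\label{eq:upper}
  Y(a,b)\leq\max\sum_{j=0}^r\bigl(S'_{i_j}(k_{j+1})-S'_{i_j}(k_j)\bigr)
  +o_P(\sqrt n),
\end{equation}
where the maximum is over these chains and these times.

For dominant $i$, we have $S'_i=S_i$. Let $i$ be nondominant, and let
$i'$ be dominant. Then $S'_i(k)-S_{i'}(k)=V(k)-vk$, where
$v=(\lambda-\lambda_i)\bar\tau>0$ and $V(\lfloor nt\rfloor)/\sqrt n$
converges to a Brownian motion. On intervals of length at most
$\delta n$, the increments of $V(k)-vk$ are bounded above by the
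modulus of continuity of $V$. On longer subintervals of $[0,n]$, they
are all negative with probability tending to $1$. Letting $\delta\to0$,
we see that the largest increment of $S'_i-S_{i'}$ on $[0,n]$ is
$o_P(\sqrt n)$.

We may therefore replace each nondominant index in \eqref{eq:upper} by
any dominant one. We use the closest dominant entry to its left, or the
closest one to its right if there is none on the left. If the chain has
no dominant entry, we use one fixed dominant index throughout. After
merging equal consecutive entries, we get an element of $\boC_\pi$.
\end{proof}

\begin{lem}
\label{lem:lower}
For $t\in(0,1]$, we have
$(\Psi(0,\lfloor nt\rfloor)-Y(0,\lfloor nt\rfloor))^+=o_P(\sqrt n)$.
\end{lem}
\begin{proof}
Fix $(i_0,\dots,i_r)\in\boC_\pi$ and $0=t_0<t_1<\dots<t_{r+1}=t$, and
let $k_j=\lfloor nt_j\rfloor$. Given $\epsilon>0$, take $\ell$ from
Lemma~\ref{lem:escape}. For large $n$, we can write
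\[
  \pi(h_{0,k_{r+1}})=x_0U_1x_1\cdots U_rx_r,
\]
where $x_0=\pi(h_{0,k_1})$, and $U_j=\pi(h_{k_j,k_j+\ell})$,
$x_j=\pi(h_{k_j+\ell,k_{j+1}})$ for $j\geq1$. These factors are
independent. Condition on the $x_j$, and apply Lemma~\ref{lem:escape}
to the multilinear map $(a_1,\dots,a_r)\mapsto x_0a_1x_1\cdots a_rx_r$.
Its norm is bounded from below by Lemma~\ref{lem:tensor}. With
probability at least $1-r\epsilon$, we get
\[
  \log\norm{\pi(h_{0,k_{r+1}})}\geq
  \sum_{j=0}^r\log\norm{\rho_{i_j}(x_j)}-C(\epsilon).
\]
Since $\epsilon$ is arbitrary, \eqref{eq:mult} and \eqref{eq:maxN} show
that
\[
  \Bigl(\sum_{j=0}^r\bigl(S_{i_j}(k_{j+1})-S_{i_j}(k_j)\bigr)
  -Y(0,\lfloor nt\rfloor)\Bigr)^+=o_P(\sqrt n).
\]
The same holds for the maximum over all elements of $\boC_\pi$ and over
a finite $\delta$-dense set of tuples $(t_j)$. This maximum is within
$2D\,\Omega_n(\delta)$ of $\Psi(0,\lfloor nt\rfloor)$, and we conclude
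by \eqref{eq:modulus}.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:general}]
We first make the lower bound uniform in time. Let $\delta$ be the
inverse of an integer. Given $a\leq n$, let $b\geq a$ be the next point
of the grid $\{\lfloor j\delta n\rfloor: 1\leq j\leq1/\delta\}$. Then
$\Psi(a,b)\leq D\,\Omega_n(\delta)$ and
$\Psi(0,b)\geq\Psi(0,a)-\Omega_n(\delta)$. The norm is
submultiplicative and the grid has a fixed number of points, so the two
lemmas give, uniformly in $a$,
\[
  Y(0,a)\geq Y(0,b)-Y(a,b)
  \geq\Psi(0,a)-(D+1)\Omega_n(\delta)-o_P(\sqrt n).
\]
With \eqref{eq:modulus} and Lemma~\ref{lem:upper}, this proves
\[
  \max_{a\leq n}|Y(0,a)-\Psi(0,a)|=o_P(\sqrt n).
\]
The functional in Definition~\ref{def:lpp} is Lipschitz for the uniform
norm. Hence $Y(0,\lfloor nt\rfloor)/\sqrt n$ converges to the last
passage process of $\tilde\beta$ and $\boC_\pi$. This convergence is
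joint in $\pi$, since all the approximations are functionals of the
single process $(S_i)_i$.

It remains to return to the original time. For $n\geq|w_0|$, let $k(n)$
be the largest $k$ with $|w_0|+\tau_k\leq n$, and let $k(n)=0$ for
smaller $n$. Then
\[
  \bigl|\log\norm{\pi(L_n)}-n\lambda-Y(0,k(n))\bigr|
  \leq C\bigl(N(w_0)+N(w_{k(n)+1})\bigr).
\]
By the law of large numbers, $k(\lfloor nt\rfloor)/n\to t/\bar\tau$
almost surely, uniformly for bounded $t$. The right hand side is thus
negligible by \eqref{eq:maxN}. Since the limit process is continuous,
the time change only replaces $\tilde\beta$ with $\beta$.
\end{proof}

\subsection{The case of infinite variance}

We now prove the second part of Theorem~\ref{thm:general}. Choose a
block decomposition for which the standard representation satisfies
\eqref{eq:mult}. Write $f(g)=\log\norm{g}$, $Z=f(g_1)$ and
$N=N(g_1)$. As $|\det g_1|=1$, we have $0\leq Z\leq N\leq1+dZ$. Let
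\[
  \omega(b)=E\min(1,N^2/b^2)=b^{-2}\int_0^b2y\,p(y)\dd y.
\]
This function is continuous, positive and nonincreasing, with
$\omega(1)=1$, and it tends to $0$ at infinity. The function
$b^2\omega(b)$ is nondecreasing, and it tends to infinity because
$N\notin L^2$. As in \cite[Section~2]{G10}, we have
\begin{equation}
\label{eq:square}
  \bigl(E\min(1,N/b)\bigr)^2=o(\omega(b))\qquad\text{as }b\to\infty.
\end{equation}
Indeed, for any $y$, the left hand side is at most
$2y^2/b^2+2p(y)\omega(b)$ by the Cauchy-Schwarz inequality.

Write $w=w_1$ and $x_j=\min(1,N^{(j)}(w)/b)$. Integrating
\eqref{eq:tame} over $y\in[0,b]$, and using $p(y)\to0$, we obtain
\begin{equation}
\label{eq:gain}
\begin{gathered}
  E(|w|x_1)\leq CE\min(1,N/b),\qquad E(|w|^2x_1^2)\leq C\omega(b),\\
  E(|w|^2x_2^2)\leq Cb^{-2}\int_0^b2y\,p(y)^2\dd y=o(\omega(b)).
\end{gathered}
\end{equation}
The last estimate is useful because a large cancellation requires two
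large letters. The same gain underlies \cite{Pen26}.

\begin{lem}
\label{lem:compare}
If $n\omega(b_n)$ is bounded, there are $c_n\in\R$ such that, for every
$t\in\R$,
\[
  E\bigl(e^{\ic t(f(L_n)-c_n)/b_n}\bigr)-E(e^{\ic tZ/b_n})^n\to0.
\]
\end{lem}
\begin{proof}
The assumption implies $b_n\to\infty$, and then $b_n^2/n\to\infty$. Let
$k=\lfloor n/\bar\tau\rfloor$. By the central limit theorem for
$\tau_j$, if $K$ is large, then with probability close to $1$ the
letter $g_n$ lies in a block $w_j$ with $|j-k|\leq K\sqrt n$. In this
case,
\[
  |f(L_n)-f(h_{0,k})|\leq N(w_0)+\sum_{|j-k|\leq K\sqrt n}N(w_j).
\]
The right hand side is $o_P(b_n)$, since
$\sqrt n\,E\min(1,N(w)/b_n)\to0$ by \eqref{eq:square} and
\eqref{eq:gain}. With the first part of Lemma~\ref{lem:additive}, we
get constants $c'_n$ such that
\begin{equation}
\label{eq:sumblocks}
  f(L_n)=f(h_1)+\dots+f(h_k)+c'_n+o_P(b_n).
\end{equation}

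We now compare one block with its letters. Let
$\Delta=f([w])-\sum_{g\in w}f(g)$. Isolating the letter with the
largest value of $N$ shows that $|\Delta|\leq2|w|N^{(2)}(w)$. For fixed
$t$, we claim that
\begin{equation}
\label{eq:oneblock}
  e^{\ic tf([w])/b}-1=\sum_{g\in w}(e^{\ic tf(g)/b}-1)
  +\ic t\,\frac{\Delta}{b}\,1_{N^{(2)}(w)\leq b}+O(|w|^2x_1x_2).
\end{equation}
If $N^{(2)}(w)>b$, then $x_1=x_2=1$ and this is trivial. Otherwise, let
$\zeta_l$ be the numbers $e^{\ic tf(g)/b}$ for the letters $g$ of $w$,
and let $\zeta$ be their product. Then
\[
  \Bigl|\zeta-1-\sum_l(\zeta_l-1)\Bigr|
  \leq\sum_{l<l'}|\zeta_l-1|\,|\zeta_{l'}-1|\leq C|w|^2x_1x_2.
\]
Moreover, $|\zeta-1|\leq C|w|x_1$ and $|\Delta|/b\leq2|w|x_2$, so that
$\zeta\cdot(e^{\ic t\Delta/b}-1)=\ic t\Delta/b+O(|w|^2x_1x_2)$. This
proves \eqref{eq:oneblock}.

For a bounded measurable function $\psi$, the averages
$n^{-1}\sum_{l\leq n}\psi(g_l)$ converge almost surely to
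$E(\sum_{g\in w}\psi(g))/\bar\tau$, by the law of large numbers for the
blocks. By stationarity, this limit equals $E(\psi(g_1))$. Take
expectations in \eqref{eq:oneblock}, and bound the error with
\eqref{eq:gain} and the Cauchy-Schwarz inequality. We get
\[
  E(e^{\ic tf(h_1)/b})-1=\bar\tau\bigl(E(e^{\ic tZ/b})-1\bigr)
  +\ic t\,c(b)+o(\omega(b)),
\]
where $c(b)$ is real and does not depend on $t$. The squares of
$E(e^{\ic tf(h_1)/b})-1$ and of $E(e^{\ic tZ/b})-1$ are $o(\omega(b))$,
by \eqref{eq:square} and \eqref{eq:gain}. Taking logarithms, we obtain
\[
  E(e^{\ic tf(h_1)/b_n})^k=E(e^{\ic tZ/b_n})^n\,e^{\ic tkc(b_n)+o(1)}.
\]
Together with \eqref{eq:sumblocks}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:general}]
Assume that one of the two convergences in Theorem~\ref{thm:heavy}
holds. It suffices to show that $n\omega(B_n)$ is bounded. Indeed,
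Lemma~\ref{lem:compare} then gives the other convergence, with
$A_n=A'_n+c_n$.

Suppose that $n\omega(B_n)\to\infty$ along a subsequence. Choose $b_n$
with $n\omega(b_n)=1$. All limits below are taken along the
subsequence. Eventually $B_n<b_n$, and then
$n\omega(B_n)\leq b_n^2/B_n^2$ since $b^2\omega(b)$ is nondecreasing.
Thus $B_n/b_n\to0$. One of the two terms in Lemma~\ref{lem:compare}
therefore has modulus tending to $1$ for every $t$, and so does the
other. This gives $n(1-|E(e^{\ic tZ/b_n})|^2)\to0$. We have
\[
  1-|E(e^{\ic tZ/b})|^2=2E(1-\cos(tZ/b))-|E(e^{\ic tZ/b})-1|^2,
\]
and the last term is $o(\omega(b))$. Hence $nE(1-\cos(tZ/b_n))\to0$.
For $t\in[0,1]$, this quantity is at most $2n\omega(b_n)=2$. Integrate
over $t\in[0,1]$, and use $1-\sin(x)/x\geq c\min(1,x^2)$. We find
$nE\min(1,Z^2/b_n^2)\to0$. Since $N\leq1+dZ$ and $n/b_n^2\to0$, this
implies $n\omega(b_n)\to0$, a contradiction.
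\end{proof}

\section{Construction of block decompositions}
\label{sec:dec}

We prove Proposition~\ref{prop:dec} by starting from a first block
decomposition and grouping its blocks several times.

\subsection{Tame words}

The concatenation of two independent tame words is tame. A word whose
law is bounded by a multiple of the law of a tame word is also tame. We
need one more stability property.

\begin{lem}
\label{lem:tame}
Let $u_1,u_2,\dots$ be i.i.d.\ tame words. Let $J\geq0$ be a random
integer such that $P(J=n\mid u_i,u_j)\leq C\theta^n$ for all $i,j,n$,
where $\theta<1$. Then $u_1\cdots u_J$ is tame.
\end{lem}
\begin{proof}
Let $j\in\{0,1,2\}$. If $u_1\cdots u_n$ has at least $j$ letters with
$N>y$, there is a set $H\subset\{1,\dots,n\}$ with at most two elements
such that the words $(u_i)_{i\in H}$ contain $j$ such letters. Given
these words, the Cauchy-Schwarz inequality bounds the conditional
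expectation of $1_{J=n}\exp(c\sum_{i\leq n,\,i\notin H}|u_i|)$ by
$(C\theta^nE(e^{2c|u_1|})^n)^{1/2}$. For small $c$, this is at most
$C\theta_1^n$ with $\theta_1<1$. The concatenation of the
$(u_i)_{i\in H}$ is tame, so the pair $(n,H)$ contributes at most
$C\theta_1^np(y)^j$ to the expectation we have to bound. Summing over
$H$ and $n$ proves the lemma.
\end{proof}

\subsection{A first decomposition}

\begin{lem}
\label{lem:first}
Both models have a block decomposition with group $G$.
\end{lem}
\begin{proof}
Let $\hat G$ be the Zariski closure of $\Gamma_0$. We first construct a
decomposition with group $\hat G$. In the independent model, we use
words of length one. In the Gibbs-Markov model, we use a classical
regeneration argument, see \cite{Lal,Kor}.

Let $C_0$ be the Lipschitz constant of the logarithms of the jacobians,
and fix $R$ with $R'=\gamma R+C_0<R$. Call a probability density on an
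element of $\alpha$ \emph{regular} if its logarithm is $R$-Lipschitz.
If $x$ has a regular density on $a$, then $Tx$ has a density on $T(a)$
whose logarithm is $R'$-Lipschitz. As $X$ is bounded and $m(T(a))$ is
bounded from below, we obtain
\begin{equation}
\label{eq:transition}
  C^{-1}m(a')\leq P(Tx\in a')\leq Cm(a')
  \qquad\text{for }a'\in\alpha,\ a'\subset T(a).
\end{equation}
Let $m_*=m(\,\cdot\mid a_*)$. A probability density $\phi$ with respect
to $m_*$ whose logarithm is $R'$-Lipschitz is bounded from below by a
uniform constant. Hence there is a uniform $\theta\in(0,1)$ such that
$\phi>\theta$ and $(\phi-\theta)/(1-\theta)$ is regular.

Let $x$ have law $m$. We reveal its itinerary one symbol at a time, and
we place cuts as follows. Suppose that $k\geq1$ and $T^kx\in a_*$. Let
$\phi$ be the conditional density of $T^kx$ given the history, that is,
the symbols up to time $k$ and the earlier cuts. With probability
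$\theta/\phi(T^kx)$, cut the sequence just before the letter $F(T^kx)$.
Given the history, a cut occurs with probability $\theta$. If it
occurs, $T^kx$ has conditional law $m_*$. If it does not, $T^kx$ has
the conditional density $(\phi-\theta)/(1-\theta)$. By induction, all
the conditional densities are regular, and the construction is well
defined. At each cut, it restarts from $m_*$ independently of the
history. The words between successive cuts are therefore i.i.d., and
each loop occurs as such a word with positive probability.

Each $T(a)$ contains one of finitely many fixed elements of $\alpha$,
and there is an admissible path from each of them to $a_*$. By
\eqref{eq:transition}, there are $n_0$ and $c>0$ such that, whatever
the history, a cut occurs in the next $n_0$ steps with probability at
least $c$. Also by \eqref{eq:transition}, the next letter satisfies
$N>y$ with conditional probability at most $Cp(y)$. The same bound
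holds for the first letter $F(a_*)$ of a block, with $C=1/m(a_*)$. Now
prescribe $j\leq2$ positions among the first $n$. The other positions
contain at least $n/n_0-C$ disjoint intervals of length $n_0$. By
successive conditioning, the probability that a block has length $n$
and has $N>y$ at the prescribed positions is at most
$C(1-c)^{n/n_0}p(y)^j$. Summing over the positions and over $n$, we see
that the blocks are tame.

Finally, in both models, consider the random walk $h_{0,k}$ in the
finite group $\hat G/G$, and group the blocks between its successive
returns to the identity. From any starting point, this walk avoids the
identity for $n$ steps with exponentially small probability. If two of
the first $n$ steps are fixed, there remain at least $(n-2)/3$
consecutive free steps. So Lemma~\ref{lem:tame} applies to the return
time, and the new blocks are tame. The closed semigroup they generate
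contains all the elements of the old semigroup that belong to $G$.
These are Zariski dense in $G$, since $G$ is Zariski open in $\hat G$.
\end{proof}

\subsection{Semigroups on which the norm is almost multiplicative}

The next lemma is in the spirit of the theorem of Abels, Margulis and
Soifer \cite{AMS}. It does not require proximality.

\begin{lem}
\label{lem:schottky}
Let $\Gamma$ be a Zariski dense subsemigroup of a Zariski connected
group $G$, let $\rho:G\to\GL(V)$ be an irreducible rational
representation, and let $\epsilon>0$. There are $c>0$ and nonempty
relatively open subsets $\boG,O_1,\dots,O_M,O'_1,\dots,O'_M$ of
$\Gamma$ such that:
\begin{enumerate}
\item $\norm{\rho(gg')}\geq c\norm{\rho(g)}\norm{\rho(g')}$ for all
$g,g'$ in the semigroup generated by $\boG$;
\item for each $g\in\Gamma$, we have $O_i\,g\,O'_j\subset\boG$ for all
but at most $\epsilon M^2$ pairs $(i,j)$.
\end{enumerate}
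\end{lem}
\begin{proof}
Let $D=\dim V$, and write $\hat x=x/\norm{x}$ for nonzero
$x\in\End(V)$. The closure $\bar\Gamma$ of $\R_+\rho(\Gamma)$ in
$\End(V)$ is a semigroup. Let $z$ be a nonzero element of $\bar\Gamma$
of minimal rank. By irreducibility, $z\rho(g)z\neq0$ for some
$g\in\Gamma$. Replacing $z$ with $\rho(g)z$, we may assume that
$z^2\neq0$.

Fix $M\geq2D/\epsilon$. Choose successively $b_i=z\rho(\gamma_i)$, for
$1\leq i\leq M$ and $\gamma_i\in\Gamma$, so that $b_i$ does not vanish
identically on any nonzero intersection of kernels of its predecessors.
This is possible because, by irreducibility, each of these finitely
many conditions defines a nonempty Zariski open subset of $G$. Any $D$
of the kernels then have trivial intersection. Hence, for nonzero
$x\in\End(V)$, we have $b_ix=0$ for fewer than $D$ indices $i$. Arguing
in the same way with transposes, we find $a_j=\rho(\gamma'_j)z$ such
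that $xa_j=0$ for fewer than $D$ indices $j$. Thus $b_ixa_j=0$ for at
most $2DM\leq\epsilon M^2$ pairs. By compactness, there is $c_0>0$ such
that, for each $x$,
\begin{equation}
\label{eq:generic}
  \norm{b_ixa_j}\geq c_0\norm{x}
  \quad\text{for all but at most $\epsilon M^2$ pairs }(i,j).
\end{equation}
Note also that $a_jb_i=\rho(\gamma'_j)z^2\rho(\gamma_i)\neq0$ for all
$i,j$.

Let $\boK$ be the compact set of elements of norm one in
$\bar\Gamma\cap\bigcup_{i,j}b_i\End(V)a_j$. By minimality of the rank,
an element of $\boK$ has the same image as some $b_i$ and the same
kernel as some $a_j$. As $a_jb_i\neq0$, the product of two elements of
$\boK$ is nonzero, and it is a positive multiple of an element of
$\boK$. By compactness, there are $c,\eta_1\in(0,1)$ with the following
property: any product of two or three matrices of norm one, each within
distance $\eta_1$ of $\boK$, has norm at least $c$. Let
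$\eta=c\eta_1/4$, and
\[
  \boG=\{g\in\Gamma:\dist(\widehat{\rho(g)},\boK)<\eta\}.
\]

We claim that $\dist(\widehat{\rho(g)},\boK)\leq\eta_1$ for every
product $g$ of elements of $\boG$. This implies (1). We use induction
on the number of factors. If there are at least two, then $\rho(g)$ is
a positive multiple of $yxy'$. Here $y,y'$ have norm one and are within
$\eta$ of elements $\kappa,\kappa'$ of $\boK$, and $x$ is either the
identity or a shorter normalized product. By the induction hypothesis,
$\norm{yxy'}\geq c$. Moreover, $\norm{yxy'-\kappa x\kappa'}\leq2\eta<c$.
So $\kappa x\kappa'$ is nonzero, and its normalization belongs to
$\boK$. This normalization is within $4\eta/c=\eta_1$ of
$\widehat{\rho(g)}$, which proves the claim.

Finally, let $O_i$ and $O'_j$ be the sets of $g\in\Gamma$ such that
$\widehat{\rho(g)}$ is at distance less than $\eta'$ from $\hat b_i$
and from $\hat a_j$, respectively. They are nonempty. If $(i,j)$
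satisfies \eqref{eq:generic} for $x=\rho(g)$, then the normalization of
any element of $\rho(O_igO'_j)$ is within $C\eta'$ of the normalization
of $b_i\rho(g)a_j$, which is in $\boK$. The constant $C$ does not
depend on $g$, so (2) holds for small $\eta'$.
\end{proof}

\subsection{Grouping the blocks}

Given a block decomposition, we can \emph{insert empty words}: each new
block is empty with probability $1/2$, and is otherwise the next old
block. This preserves tameness, the group, and any estimate
\eqref{eq:mult} that was satisfied.

\begin{lem}
\label{lem:stack}
Consider a block decomposition whose group $G$ is Zariski connected,
and an irreducible rational representation $\rho$ of $G$. By inserting
empty words and grouping consecutive blocks, one can obtain a block
decomposition with group $G$ for which $\rho$ satisfies
\eqref{eq:mult}.
\end{lem}
\begin{proof}
Insert empty words. Let $\Gamma$ be the closed semigroup generated by
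the support of the law of $h_1$, and apply Lemma~\ref{lem:schottky}
with $\epsilon=1/100$.

\emph{Step 1: units.} Since $h_1$ has an atom at the identity, there is
$\ell$ such that $h_{0,\ell}$ belongs to each $O_i$ and each $O'_j$
with positive probability. Let $\nu$ be the average over $i$ of the
laws of $(w_1,\dots,w_\ell)$ conditioned on $h_{0,\ell}\in O_i$. Define
$\nu'$ in the same way with the $O'_j$. For small $\theta>0$, the law
$\Pi$ of $(w_1,\dots,w_{2\ell})$ can be written as
\[
  \Pi=\theta\,\nu'\otimes\nu+(1-\theta)\Pi',
  \qquad\text{with }\Pi/2\leq\Pi'\leq2\Pi.
\]
Split the sequence of blocks into groups of $2\ell$, and draw each
group according to this mixture. Cut in the middle of each group drawn
from $\nu'\otimes\nu$. After a finite initial word, the sequence
becomes a concatenation of i.i.d.\ \emph{units}
\[
  u_k=s_k\,y_k\,s'_k,\qquad k\geq1.
\]
The three parts are independent. The words $s_k$ and $s'_k$ come from
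$\nu$ and $\nu'$, and $y_k$ consists of a geometric number of groups
with law $\Pi'$. By Lemma~\ref{lem:tame}, the units are tame.

For $0\leq i<k$, call the pair $(i,k)$ \emph{good} if
$[u_{i+1}\cdots u_k]\in\boG$, and \emph{bad} otherwise. By
Lemma~\ref{lem:schottky}, conditionally on everything except $s_{i+1}$
and $s'_k$, this pair is bad with probability at most $\epsilon$.

\emph{Step 2: a stack.} Start with a stack containing the integer $0$.
At step $k=1,2,\dots$, proceed as follows. If the stack is empty, push
$k$. Otherwise, let $i$ be its top element. If $(i,k)$ is good, push
$k$. If it is bad, remove $i$ and do not push $k$; we call this a
\emph{failure}.

Prescribe which of the first $n$ steps are failures, and let $n_f$ be
their number. This determines the pairs that are tested. Let $(i,k)$ be
a failed pair, and let $(i',k')$ be an earlier one. Then $k'\neq i$,
because $i$ was pushed. If $k'>i$, then $i$ was in the stack at step
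$k'$ and was not removed, so that $i'>i$. Whether $k'<i$ or $i'>i$, the
product $[u_{i'+1}\cdots u_{k'}]$ involves neither $s_{i+1}$ nor
$s'_k$. Integrating the failures one at a time, from the last to the
first, we see that the prescription has probability at most
$\epsilon^{n_f}$. Each word $s_l$ or $s'_l$ is an endpoint of at most
one failed pair. Hence, conditionally on any two units, the probability
is at most $\epsilon^{n_f-4}$. Since $2^n\epsilon^{n/2}=5^{-n}$, the
event $F_n$ that at least $n/2$ of the first $n$ steps are failures
satisfies
\begin{equation}
\label{eq:failures}
  P(F_n)\leq5^{-n},\qquad P(F_n\mid u_i,u_j)\leq\epsilon^{-4}5^{-n}.
\end{equation}

\emph{Step 3: the new blocks.} Call an integer \emph{permanent} if it
enters the stack and is never removed. Let $\Sigma$ be the event that
$0$ is permanent. If $0$ is removed at step $n$, then $F_n$ holds.
Hence $P(\Sigma)\geq3/4$. Once $k$ has been pushed, the evolution of
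the stack from $k$ upwards only depends on $(u_{k+1},u_{k+2},\dots)$,
and $k$ is permanent exactly when this shifted sequence belongs to
$\Sigma$. In particular, each time the stack is empty, the next integer
is permanent with conditional probability at least $3/4$. So there is
almost surely a first permanent integer.

On $\Sigma$, let $J$ be the smallest positive permanent integer, and
let $J=0$ outside of $\Sigma$. If $J>n\geq1$, the stack is reduced to
$0$ after some step $n'\geq n$, and then $F_{n'}$ holds. By
\eqref{eq:failures} and Lemma~\ref{lem:tame}, $J$ is finite and
$u_1\cdots u_J$ is tame. It remains tame under $P(\,\cdot\mid\Sigma)$.

Let $k_0<k_1<\cdots$ be the permanent integers. The event $\{k_j=k\}$
is the intersection of two events. The first is that $k$ enters the
stack above exactly $j$ elements, and it depends on $u_1,\dots,u_k$.
The second is that $(u_{k+1},u_{k+2},\dots)\in\Sigma$. When both hold,
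$k_0,\dots,k_{j-1}$ are the elements below $k$. Therefore
$(u_{k_j+1},u_{k_j+2},\dots)$ has law $P(\,\cdot\mid\Sigma)$ and is
independent of $(k_0,\dots,k_j,u_1,\dots,u_{k_j})$. It follows that the
words $u_{k_{j-1}+1}\cdots u_{k_j}$, for $j\geq1$, are i.i.d.\ and
tame. We take them as the new blocks. The integer $k_j$ was pushed
directly on $k_{j-1}$, so the product of each new block is in $\boG$.
The first part of Lemma~\ref{lem:schottky} gives \eqref{eq:mult}.

\emph{Step 4: the group.} Let $G'\subset G$ be the group of the new
decomposition. We have $J=1$ exactly when $[u_1]\in\boG$ and
$(u_2,u_3,\dots)\in\Sigma$. Hence, almost surely, $[u_1]\in\boG$
implies $[u_1]\in G'$. For every $j$, the law of $h_{0,2\ell j}$ is
absolutely continuous with respect to the law of $[y_1]$, because
$\Pi'\geq\Pi/2$. If $s,s'$ are independent words coming from $\nu,\nu'$
and independent of the old blocks, we deduce that
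\begin{equation}
\label{eq:dense}
  P\bigl([s]\,h_{0,2\ell j}\,[s']\in G'\bigr)\geq1-\epsilon
  \qquad\text{for all }j.
\end{equation}
Suppose that $G'\neq G$. Some polynomial vanishes on $G'$ but not on
$G$. It can be written as $\varphi\circ\pi$, where $\pi$ is a sum of
tensor powers of the standard representation and $\varphi$ is a nonzero
linear form on the span of $\pi(G)$. Condition on $s$ and $s'$, and
apply the first part of Lemma~\ref{lem:escape}. The probability in
\eqref{eq:dense} tends to $0$ as $j\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
Start from Lemma~\ref{lem:first}, and apply Lemma~\ref{lem:stack}
successively to each representation of the family. Grouping consecutive
blocks preserves the estimates \eqref{eq:mult} already obtained. At the
end, insert empty words.
\end{proof}

\appendix

\section{Last passage processes}
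\label{sec:app}

In this appendix, $W$ is the last passage process associated to $\beta$
and $\boC$. We assume that each index of $I$ appears in some element of
$\boC$.

\begin{proof}[Proof of the converse in Theorem~\ref{thm:main}]
Let $\xi=(\xi_i)_{i\in I}$ be distributed as $\beta(1)$. To
$(i_0,\dots,i_r)\in\boC$, associate the bidiagonal matrix with diagonal
entries $e^{\xi_{i_0}},\dots,e^{\xi_{i_r}}$ and with entries $1$ just
above the diagonal. Let $g$ be the direct sum of these matrices. Then
$N(g)\in L^2$. Build $g_1,g_2,\dots$ in this way from independent
copies $\xi^{(1)},\xi^{(2)},\dots$ of $\xi$.

The sum of the entries of $L_n$ is comparable to $\norm{L_n}$. It is a
sum of polynomially many positive terms, one for each monotone path in
one of the summands. Hence $\log\norm{L_n}$ equals
\[
  \max_{(i_0,\dots,i_r)\in\boC}\ \
  \max_{0=k_0\leq\dots\leq k_{r+1}=n}\ \
  \sum_{j=0}^r\ \sum_{k_j<l\leq k_{j+1}}\xi^{(l)}_{i_j},
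\]
up to an error $O(1+\log n+\max_{l\leq n}|\xi^{(l)}|)$. By Donsker's
theorem, the limit process is $W$.
\end{proof}

\begin{prop}
The variable $W(1)$ is gaussian or constant if and only if all the
$\beta_i$ coincide almost surely.
\end{prop}
\begin{proof}
If the $\beta_i$ coincide, then $W=\beta_i$. Conversely, assume that
$W(1)$ is gaussian or constant, and let $\sigma^2=\max_i\Var\beta_i(1)$.
Since $W(1)\geq\beta_i(1)$ for all $i$, a comparison of upper tails
gives $\Var W(1)\geq\sigma^2$.

On the other hand, $W(1)$ is a countable supremum of Wiener integrals
of variance at most $\sigma^2$. Its Malliavin gradient thus has norm at
most $\sigma$. If $W(1)=\sum_{k\geq0}W_k$ is the expansion in Wiener
chaos, we get $\sum_kkE(W_k^2)\leq\sigma^2\leq\sum_{k\geq1}E(W_k^2)$.
So $W_k=0$ for $k\geq2$. Let $W'$ be the last passage process of
$-\beta$. Then $W(1)+W'(1)=2W_0$ is constant. This sum is at least
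$|\beta_i(1)-\beta_j(1)|$ for all $i,j$. A bounded centered gaussian
variable vanishes, so $\beta_i=\beta_j$.
\end{proof}

\end{document}
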